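\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{times}
\usepackage{hyperref}

\newcommand\R{\mathbb R}
\newcommand\bE{\mathbb E}
\newcommand\bP{\mathbb P}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\cE{\mathcal E}
\newcommand\cF{\mathcal F}
\newcommand\cT{\mathcal T}
\newcommand\pa{\partial}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}

\title{Harnack Inequalities and Uniqueness in Law for Singular Diffusions
Arising in the Dynamics of Coulomb Gases}
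\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study Brownian particles with logarithmic interactions that may have either
sign, may be anisotropic, and may vary in strength from point to point. We prove
existence and uniqueness in law, from every initial configuration, whenever the
effective dimensions of all collisions have a positive lower bound. For the
planar gas of positive and negative charges this answers a question of van
Meurs, Peletier and Slangen, at every temperature above collapse, and we also
obtain two-sided bounds for the transition density. The method comes from
Epstein and Mazzeo's analysis of Kimura operators. The singular drift is absorbed
into a weight with variable exponents, which satisfies doubling and Poincar\'e
inequalities although it need not belong to $A_2$. From the resulting Harnack
inequality we deduce that the resolvent is regular enough along the collision
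set for Dynkin's formula to hold for every solution.
\end{abstract}

\section{Introduction}

The motion of $N$ charges $q_i=\pm1$ in the plane, under Coulomb forces and
thermal noise, is described by the equations
\begin{equation}\label{coulomb}
 dX^i_t=dW^i_t+\gamma\sum_{j\ne i}q_iq_j\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt,
 \qquad i=1,\dots,N.
\end{equation}
Here $\gamma>0$ is proportional to the inverse temperature. Opposite charges
collide for every $\gamma$, and the drift is not locally square integrable. Van
Meurs, Peletier and Slangen~\cite{MPS} constructed global solutions for
sufficiently weak interaction, and asked whether solutions are unique in some
sense. We answer this question as part of a theorem on a larger class of
equations.

Let $\cH$ be a finite family of proper linear subspaces of $\R^n$, with union
$\Sigma$. For $H\in\cH$ let $\pi_H$ be the orthogonal projection onto $H^\perp$,
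and put $r_H(x)=|\pi_Hx|$. The state space $E$ is the closure of one component of
the complement of the \emph{hyperplanes} in $\cH$. It is a convex cone, and it is
all of $\R^n$ if there are no hyperplanes. On $E^\circ=E\setminus\Sigma$ we
consider
\begin{equation}\label{operator}
 \cL=\tfrac12\Delta+b\cdot\nabla,\qquad
 b=\sum_{H\in\cH}k_H\,\nabla\log\psi_H+b_0 .
\end{equation}
Each $\psi_H$ is a function of $\pi_Hx$ that is positively homogeneous of degree
one, and smooth and positive off $H$. The main example is $\psi_H=r_H$. The
\emph{couplings} $k_H$ are real $C^1$ functions on $\R^n$, bounded together with
their gradients. The vector field $b_0$ is Borel, and $|b_0|\le C\Lambda$, where
\begin{equation}
 \Lambda=1+\sum_{H\in\cH}|\nabla k_H|\max\{0,-\log r_H\}.
\end{equation}
Note that $\Lambda=1$ if the couplings are constant.

For strong attraction the drift is not integrable along paths, so the equation
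has to be read through test functions. Let $\cT$ be the algebra of functions
$f\in C^2_c(\R^n)$ such that $|\pi_H\nabla f|\le C_f\,r_H$ on $E$ for every
$H\in\cH$. For such functions $|\cL f|\le C\Lambda$.

\begin{definition}\label{defsol}
A \emph{solution} for $\cL$ is a continuous adapted process $X$ with values in
$E$, together with an $n$-dimensional Brownian motion $W$ for the same
filtration, such that almost surely, for all $t$:
\begin{enumerate}
\item[(a)] $\int_0^t1_\Sigma(X_s)\,ds=0$ and $\int_0^t\Lambda^2(X_s)\,ds<\infty$;
\item[(b)] $f(X_t)=f(X_0)+\int_0^t\nabla f(X_s)\cdot dW_s+\int_0^t\cL f(X_s)\,ds$
for each $f\in\cT$.
\end{enumerate}
If these hold for $t\le T$, with $T$ a stopping time, we speak of a solution
\emph{up to $T$}. A solution is \emph{classical} if
$\int_0^tr_H(X_s)^{-1}ds<\infty$ for all $H$ and $t$, and $dX=dW+b(X)\,dt$.
\end{definition}

\noindent
By It\^o's formula, any $E$-valued process with the last two properties satisfies
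(a) and (b). Thus uniqueness of solutions includes uniqueness in law for the
stochastic equation in its usual meaning.

For $x\in E$ let $\cH_x$ be the set of subspaces in $\cH$ that contain $x$, and
let $V_x$ be their intersection. The \emph{dimension of the collision} at
$x\in E\cap\Sigma$ is
\begin{equation}
 \delta(x)=\codim V_x+2\sum_{H\in\cH_x}k_H(x).
\end{equation}
Our only further hypothesis is that
\begin{equation}\label{S}\tag{S}
 \delta(x)\ge\delta_0>0\quad\text{for all }x\in E\cap\Sigma .
\end{equation}

\begin{theorem}[Theorem~\ref{main}]
If \eqref{S} holds, then from every point of $E$ there is a solution for $\cL$,
and its law is unique. If $\delta_0>1$ the solution is classical.
\end{theorem}

\noindent
No solution starts from a point where $\delta<0$; see Remark~\ref{sharp}. For
\eqref{coulomb} we obtain the following.

\begin{theorem}[Theorem~\ref{plasma}]
For $0<\gamma<1$, any $N$ and any choice of signs, \eqref{coulomb} has a
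solution from every initial configuration, and it is unique in law. For all
$t>0$ the transition density is bounded above and below by expressions of the form
\[
 C\,t^{-N}\prod_{i<j}\Big(\frac{|y_i-y_j|}{\sqrt t+|y_i-y_j|}\Big)^{2\gamma q_iq_j}
 e^{-c|x-y|^2/t}.
\]
The solution is classical if $\gamma<\frac12$. When both signs occur, neither
threshold can be improved.
\end{theorem}

Most earlier work concerns the Keller--Segel system, in which all pairs attract
with the same constant strength. Fournier and Jourdain~\cite{FJ} constructed
solutions up to the first triple collision, and proved uniqueness in law for two
particles. Cattiaux and P\'ed\`eches~\cite{CP} studied uniqueness in the range
where only binary collisions occur. Fournier and Tardy~\cite{FT} analyzed the
supercritical system through its Dirichlet form. The result closest to ours is
that of Tardy~\cite{Tardy}, who gives a pathwise meaning to the Keller--Segel
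equations and proves uniqueness in law up to blow-up. He suggests that his
method may extend to signed and Dyson-type systems. We have not compared his
notion of solution with Definition~\ref{defsol} outside the classical range.

For signed charges, van Meurs and Tardy~\cite{MT} prove strong well-posedness of
a different process, in which colliding particles are removed. In Weyl chambers,
Ma{\l}ecki~\cite{Mal} allows variable coefficients and proves pathwise uniqueness
under structural conditions on them, among solutions that spend no time on the
boundary. Heat kernel bounds for attractive systems are given in~\cite{BK,BKM}.
It is observed in~\cite{BK} that the Gibbs density is then an $A_2$ weight, so
that the results of~\cite{FKS,St3} apply.

Two features put the present setting outside these works. With charges of both
signs the Gibbs density is not in $A_2$ once $\gamma N$ is large, because its
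reciprocal is not locally integrable. With variable couplings the size of a
cluster is not a Bessel process. Freezing the couplings does not remove this
difficulty, since the error in the drift is still of order $1/r_H$.

We deal with both by means of an idea of Epstein and Mazzeo~\cite{EM}. They write
a Kimura operator on $\R_+^n\times\R^m$ as a symmetric operator for the measure
$\prod x_i^{b_i(x;y)-1}dx\,dy$, plus a vector field with logarithmic
coefficients. They show that this measure is doubling and supports a Poincar\'e
inequality, with no appeal to $A_2$, and that the logarithms are of lower order.
Here the corresponding measure is
\begin{equation}\label{weight}
 d\mu=w\,dx,\qquad w=e^U\prod_{H\in\cH}\min\{\psi_H,1\}^{2k_H},
\end{equation}
where $U$ is any Lipschitz function on $\R^n$. The symmetric operator is
\[
 L=\tfrac12\Delta+\tfrac12\nabla\log w\cdot\nabla .
\]
We fix a Borel version of $\nabla\log w$ for which $L$ has the form
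\eqref{operator}. Then $\cL-L$ is a vector field of size $O(\Lambda)$. In
Sections~\ref{secmm} and~\ref{secexist} we carry out their program for the
weights \eqref{weight}. This yields a Harnack inequality, kernel bounds, and
one solution.

Uniqueness needs a further step. A solution crosses a layer of width $\eps$ about
$V_x$ roughly $\eps^{\delta(x)-2}$ times. To prove Dynkin's formula we therefore
need the resolvent of $L$ to be regular to an order greater than $2-\delta(x)$,
whereas Moser's theory gives only a small H\"older exponent.
Theorem~\ref{regular} closes this gap. Its proof applies the Harnack inequality a
second time, on spheres around $V_x$.

Several standard devices enter the proofs. The Poincar\'e inequality is proved
by chaining, after Jerison~\cite{Jer} and Haj{\l}asz and Koskela~\cite{HK}.
Pop~\cite{Pop} used Girsanov's theorem to handle the logarithmic terms for Kimura
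diffusions. The compactness argument for regularity goes back to
Caffarelli~\cite{Caf}; see~\cite{STV} for weights that degenerate on a
hyperplane. Induction on strata and the counting of crossings are familiar from
reflecting Brownian motion~\cite{KW,TW}. All our results are for a fixed number
of particles, and they concern uniqueness in law, not pathwise uniqueness.

\section{A Preliminary Result}

We begin with the local meaning of $\delta$. Fix $x_0\in E\cap\Sigma$, put
$V=V_{x_0}$, and write
\[
 x=(z,y)\in V^\perp\times V,\qquad r=|z|.
\]
For $H\in\cH_{x_0}$ the projection $\pi_H$ annihilates $V$. Hence every $C^2$
function of $(r^2,y)$ agrees near $x_0$ with an element of $\cT$: multiply it by
a cutoff depending on $|x-x_0|^2$. Near $x_0$ we have
\[
 b=\sum_{H\in\cH_{x_0}}k_H\nabla\log\psi_H+e,\qquad |e|\le C\Lambda .
\]
The sum takes values in $V^\perp$, and Euler's identity gives
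$z\cdot\nabla\log\psi_H=1$ for each of its terms. Therefore, near $x_0$,
\begin{equation}\label{local}
 \cL r^2=\codim V+2\sum_{H\in\cH_{x_0}}k_H+2z\cdot e,\qquad
 |\cL\phi(y)|\le C\big(|\nabla^2\phi|+\Lambda|\nabla\phi|\big).
\end{equation}

\begin{remark}\label{sharp}
Suppose that $\codim V+2\sum_{H\in\cH_{x_0}}k_H\le0$ near $x_0$, and that $X$ is
a solution starting at $x_0$. By (a), Girsanov's theorem removes $e$ up to a
positive stopping time. Under the new measure $r^2(X)$ is a non-negative local
supermartingale starting at $0$, so $X$ stays in $V$. This contradicts (a), so
no such solution exists.
\end{remark}

From now on we assume \eqref{S}, unless the contrary is stated. For $x\in E$ let
$E_x\supset E$ be the cone cut out by those walls of $E$ that belong to $\cH_x$.
It coincides with $E$ near $x$, and $E_x+V_x=E_x$. Put
$\eta=\delta_0/(4\,\#\cH)$.

\begin{proposition}\label{frozen}
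For $x\in E$, the family $\cH_x$ with the constant couplings $k_H(x)$ satisfies
\eqref{S} on $E_x$, with the same $\delta_0$. Moreover
\[
 \sup_{x\in E}\ \int_{E_x\cap\{|\xi|<1\}}\ \prod_{H\in\cH_x}r_H(\xi)^{2k_H(x)-2\eta}\,d\xi<\infty .
\]
\end{proposition}

\begin{proof}
If $\xi\in E_x$ and $t>0$ is small, then $x+t\xi\in E$ and
$\cH_{x+t\xi}=\{H\in\cH_x:\xi\in H\}$. Apply \eqref{S} at $x+t\xi$ and let $t\to0$.
This proves the first assertion.

Lowering every coupling by $\eta$ preserves \eqref{S} with $\delta_0/2$, and
there are only finitely many pairs $(\cH_x,E_x)$. It thus suffices to prove the
following. For constant couplings satisfying \eqref{S}, the integral of
$\prod r_H^{2k_H}$ over $E\cap\{|\xi|<1\}$ is bounded in terms of $\cH$, $E$,
$\delta_0$ and $\max|k_H|$.

We use induction on $\#\cH$, the empty family being trivial. Take $V=V_0$, the
intersection of all the subspaces. Each point $\xi$ of the compact set
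$E\cap\{1\le r\le2,\ |y|\le1\}$ misses some $H$. Near $\xi$ the factors with
$H\notin\cH_\xi$ are bounded. The induction hypothesis applies to the product of
the others, by the first assertion. A finite covering then bounds the integral
over this compact set. By homogeneity in $z$, the integral over
$E\cap\{2^{-j}\le r\le2^{1-j},\ |y|\le1\}$ is $2^{-j\delta(0)}$ times as large.
These contributions are summable.
\end{proof}

\section{Metric-measure Estimates}\label{secmm}

We write $B(x,\rho)$ for the intersection of a Euclidean ball with $E$. The
notation $A\asymp A'$ means that $A/A'$ lies between two positive constants. Set
\[
 \omega(x,\rho)=e^{U(x)}\prod_{H\in\cH}\min\{\rho+r_H(x),1\}^{2k_H(x)} .
\]

\begin{proposition}\label{volume}
There is a $\rho_0>0$ such that $\mu(B(x,\rho))\asymp\rho^n\omega(x,\rho)$ for
all $x\in E$ and $\rho\le\rho_0$. In particular $\mu$ is doubling on small balls.
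\end{proposition}

\begin{proof}
Let $\rho\le\frac13$ and $\xi\in B(x,\rho)$. Considering separately the cases
$r_H(x)\ge2\rho$ and $r_H(x)<2\rho$, we find that
\[
 \min\{\psi_H(\xi),1\}\asymp\min\{\rho+r_H(x),1\}\,\frac{r_H(\xi)}{\rho+r_H(x)} .
\]
Now $|k_H(\xi)-k_H(x)|\le C\rho$, and $\rho|\log\rho|$ is bounded. Hence
\begin{equation}\label{compare}
 w(\xi)\asymp\omega(x,\rho)\prod_{H\in\cH}\Big(\frac{r_H(\xi)}{\rho+r_H(x)}\Big)^{2k_H(\xi)} .
\end{equation}
As $E$ is a convex cone with interior, $B(x,\rho)$ has Lebesgue measure at least
$c\rho^n$. For a small $c'$, at least half of it is at distance $c'\rho$ or more
from $\Sigma$. There the product in \eqref{compare} is comparable to $1$, which
gives the lower bound.

For the upper bound we use Hoffman's lemma~\cite{Hof}: the distance from a point
to the solution set of a consistent finite system of linear equations and
inequalities is at most a constant times the largest violation. It gives a point
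$x_0\in E$, with $|x-x_0|\le C\rho$, that lies on every $H$ for which
$r_H(x)<2\rho$. The factors in \eqref{compare} with $H\notin\cH_{x_0}$ are
comparable to $1$. If $H\in\cH_{x_0}$, then $\rho+r_H(x)\asymp\rho$, and
$|k_H(\xi)-k_H(x_0)|\le\eta$ when $\rho_0$ is small. The corresponding factor is
thus at most $C(r_H(\xi)/\rho)^{2k_H(x_0)-2\eta}$. Since
$B(x,\rho)\subset E_{x_0}\cap\{|\xi-x_0|<C\rho\}$, we conclude by rescaling and
applying Proposition~\ref{frozen}.
\end{proof}

The estimate \eqref{compare} also shows that $w$ is comparable to a constant on
any small ball whose distance to $\Sigma$ is at least its radius. We chain such
balls to prove the Poincar\'e inequality. Let $M$ be the centered maximal operator
of $\mu$. It is bounded on $L^2(\mu)$, by the Besicovitch covering theorem.

\begin{theorem}\label{poincare}
Let $B=B(x_0,\rho)$, with $\rho$ small, and let $u\in W^{1,2}_{\rm loc}(E^\circ)$.
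Put $g=|\nabla u|1_{2B}$. For Lebesgue points $x,x'\in B\cap E^\circ$ of $u$,
\begin{equation}\label{pointwise}
 |u(x)-u(x')|\le C\rho\,\big(Mg(x)+Mg(x')\big).
\end{equation}
Consequently
\begin{equation}\label{PI}
 \inf_{c\in\R}\int_B|u-c|^2d\mu\le C\rho^2\int_{2B}|\nabla u|^2d\mu .
\end{equation}
\end{theorem}

\begin{proof}
Let $H^x=H$ if $H$ is a hyperplane, and $H^x=H+\R x$ otherwise. Each $H^x$ is a
proper subspace. Comparing volumes, we find a point $p\in B$ at distance at least
$c\rho$ from all the subspaces $H^x$ and $H^{x'}$, with $c\in(0,1)$ a fixed
constant. Put $x_t=(1-t)x+tp$. Then
\[
 r_H(x_t)\ge ct\rho\qquad\text{for }0\le t\le1 .
\]
For a hyperplane this holds because $x$ and $p$ lie on the same side of it. In the
other case it follows from $\dist(x_t,H^x)=t\dist(p,H^x)$.

Let $t_j=(1-c/8)^j$, and let $D_j$ be the Euclidean ball with center $x_{t_j}$ and
radius $ct_j\rho/4$. Then
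\[
 D_{j+1}\subset2D_j\subset E^\circ\cap2B\cap B(x,3t_j\rho),
\]
and $w$ is comparable to a constant on $2D_j$. Let $u_j$ be the Lebesgue mean of
$u$ over $D_j$. The Euclidean Poincar\'e inequality and doubling give
\[
 |u_j-u_{j+1}|\le\frac{Ct_j\rho}{\mu(2D_j)}\int_{2D_j}g\,d\mu\le Ct_j\rho\,Mg(x).
\]
Since $u_j\to u(x)$, summing gives $|u(x)-u_0|\le C\rho Mg(x)$. The chain for $x'$
starts with the same ball $D_0$, so \eqref{pointwise} follows. To get \eqref{PI},
square \eqref{pointwise} and integrate in both variables.
\end{proof}

Consider the form
\[
 \cE(u,v)=\frac12\int_E\nabla u\cdot\nabla v\,d\mu
\]
on the restrictions to $E$ of functions in $C^\infty_c(\R^n)$. It is closable,
because $w$ is continuous and positive on $E^\circ$. Its closure $(\cE,\cF)$ is a
regular, strongly local Dirichlet form. By mollification, $\cF$ contains the
Lipschitz functions of compact support. When we pass to limits we will need a
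more intrinsic test for membership in $\cF$.

\begin{corollary}\label{HW}
If $u\in W^{1,2}_{\rm loc}(E^\circ)$ is bounded, has compact support in $E$, and
$|\nabla u|\in L^2(\mu)$, then $u\in\cF$.
\end{corollary}

\begin{proof}
Let $A_m$ be the set of Lebesgue points at which $M|\nabla u|\le m$. Apply
\eqref{pointwise} with $\rho=2|x-x'|$ to nearby points, and use the boundedness
of $u$ for distant ones. This shows that $u$ is $Cm$-Lipschitz on $A_m$ when $m$
is large. Extend it from $A_m$ with the same Lipschitz constant and supremum
bound, and multiply by a fixed cutoff equal to $1$ on the support of $u$. The
resulting function $u_m\in\cF$ agrees with $u$ on $A_m$. The squared form norm of
$u-u_m$ is therefore at most $C\int_{E\setminus A_m}(m^2+|\nabla u|^2)\,d\mu$.
This tends to zero, since $M|\nabla u|\in L^2(\mu)$.
\end{proof}

The intrinsic metric of $\cE$ is a constant multiple of the Euclidean metric.
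Indeed $E$ is convex, and almost every segment in $E$ avoids $\Sigma$. A function
$h$ is \emph{harmonic} in a relatively open set $O\subset E$ if it is locally in
$\cF$ and $\cE(h,\phi)=0$ for all $\phi\in\cF$ with compact support in $O$. The set
$O$ may meet $\Sigma$. Testing with $\phi^2h$, for a Lipschitz cutoff $\phi$,
gives Caccioppoli's inequality
$\int\phi^2|\nabla h|^2d\mu\le4\int h^2|\nabla\phi|^2d\mu$.

We now quote the theorem of Grigor'yan and Saloff-Coste, in the form due to
Sturm~\cite{St3}; the version for small balls is~\cite[Theorem 2.7]{HS}. Its
hypotheses are that the form be regular and strongly local, that the intrinsic
metric be complete and induce the topology, and that doubling and \eqref{PI} hold
uniformly on small balls. All of these have been verified.

\begin{theorem}\label{harnack}
After decreasing $\rho_0$, there are positive constants $C,\alpha$ for which the
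following hold when $x\in E$ and $\rho\le\rho_0$.
\begin{enumerate}
\item Every non-negative weak solution of $\pa_tu=Lu$ in
$(0,4\rho^2)\times B(x,2\rho)$ satisfies
\[
 \sup_{(\rho^2,2\rho^2)\times B(x,\rho)}u\le C\inf_{(3\rho^2,4\rho^2)\times B(x,\rho)}u .
\]
\item If $h$ is harmonic in $B(x,2\rho)$, then
\[
 \sup_{B(x,\rho)}|h|+\rho^\alpha[h]_{C^\alpha(B(x,\rho))}
 \le C\Big(\frac1{\mu(B(x,2\rho))}\int_{B(x,2\rho)}h^2d\mu\Big)^{1/2}.
\]
\item The semigroup $P_t$ of $\cE$ has a continuous symmetric kernel with respect
to $\mu$. For $t\le\rho_0^2$ and $x,x'\in E$,
\begin{equation}\label{gauss}
 \frac{e^{-C|x-x'|^2/t}}{C\mu(B(x,\sqrt t))}\le p_t(x,x')\le
 \frac{Ce^{-|x-x'|^2/Ct}}{\mu(B(x,\sqrt t))}.
\end{equation}
\end{enumerate}
\end{theorem}

Doubling on small balls implies that volumes grow at most exponentially. Hence
$P_t1=1$, by~\cite[Theorem 4]{St1}. It follows from \eqref{gauss} that $P_t$ is
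Feller and strong Feller, and that it defines a diffusion $(\bP_x)$ starting from
every point of $E$.

\begin{remark}\label{homog}
If the couplings are constant, then $w=\prod\psi_H^{2k_H}$ has the form
\eqref{weight}, with $U=\sum2k_H\log\max\{\psi_H,1\}$. This weight is homogeneous.
By scaling, Theorem~\ref{harnack} then holds for all $\rho$ and $t$, and
$\mu(B(x,\rho))\asymp\rho^n\prod(\rho+r_H(x))^{2k_H}$.
\end{remark}

\section{From Dirichlet Forms to Stochastic Equations}

\subsection{Logarithmic Terms and Existence}\label{secexist}

The next lemma plays the role of the estimate by which logarithmic terms are
absorbed in~\cite{EM}. For a ball $B$, let $P^B_t$ be the semigroup killed on
leaving $B$, and let $G_B=\int_0^\infty P^B_t\,dt$.

\begin{lemma}\label{logs}
If $0<a<\delta_0$, then $P_t(r_H^{-a})\le C_at^{-a/2}$ for $0<t\le1$. Moreover:
\begin{enumerate}
\item $\sup_x\bE_x\exp\big(c\int_0^t\Lambda^2(X_s)\,ds\big)<\infty$ for all $c,t>0$;
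\item for every $a>0$, $\|G_B\Lambda\|_\infty\le C_a\rho^{2-a}$ on balls $B$ of
small radius $\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing one coupling $k_H$ by $k_H-a/2$ preserves \eqref{S}, with $\delta_0-a$.
Applying Proposition~\ref{volume} to both weights, we get
\[
 \int_{B(x,\rho)}r_H^{-a}\,d\mu\le C\rho^{-a}\mu(B(x,\rho))
\]
for small $\rho$. Take $\rho=\sqrt t$, and cover $E$ by the balls $B(x_j,\rho)$
centered on a maximal $\rho$-separated set. Doubling along a segment gives
$\mu(B(x_j,\rho))\le C^{1+|x-x_j|/\rho}\mu(B(x,\rho))$. Then \eqref{gauss} yields
\[
 P_t(r_H^{-a})(x)\le C\rho^{-a}\sum_jC^{|x-x_j|/\rho}e^{-|x-x_j|^2/C\rho^2}\le C\rho^{-a}.
\]
This proves the first claim for small $t$. It extends to $t\le1$ because $P_t$ is
a contraction.

For every $a>0$ we have $\Lambda\le\Lambda^2\le C_a(1+\sum r_H^{-a})$. Thus
$\sup_x\bE_x\int_0^t\Lambda^2ds\to0$ as $t\to0$, and (1) follows from
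Khas'minskii's lemma. For (2), note that the cone $E$ contains a ball of radius
$\rho$ that is disjoint from $B$ and within distance $4\rho$ of it. The lower
bound in \eqref{gauss} gives $\|P^B_{\rho^2}1\|_\infty\le1-c$. Taking $a$ small, as
we may,
\[
 \|G_B\Lambda\|_\infty\le\sum_{j\ge0}(1-c)^j\int_0^{\rho^2}\|P_t\Lambda\|_\infty\,dt
 \le C_a\rho^{2-a}.\qedhere
\]
\end{proof}

\begin{proposition}\label{exist}
For every $x\in E$ there is a solution for $\cL$ starting at $x$. If $\delta_0>1$
it is classical. When $\cL=L$ we may take its law to be $\bP_x$.
\end{proposition}

\begin{proof}
We first treat $L$. Condition (a) holds under $\bP_x$, by the existence of a
density and Lemma~\ref{logs}. Let $f\in\cT$. If $\delta_0>1$ we allow any
$f\in C^2_c(\R^n)$, in which case $|Lf|\le C(1+\sum r_H^{-1})$.

Put $\chi_\eps=\prod\chi(r_H/\eps)$, where $\chi$ is smooth, vanishes on $[0,1]$
and equals $1$ on $[2,\infty)$. For $\phi\in C_c^\infty(\R^n)$ we can integrate by
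parts in $E^\circ$ to get $\cE(f,\chi_\eps\phi)=-\int\chi_\eps\phi\,Lf\,d\mu$. The
function $\nabla\chi_\eps\cdot\nabla f$ tends to zero pointwise on $E^\circ$. It is
uniformly bounded if $f\in\cT$, and is at most $C\sum r_H^{-1}$ in the other case.
Dominated convergence gives
\begin{equation}\label{parts}
 \cE(f,\phi)=-\int\phi\,Lf\,d\mu .
\end{equation}
By approximation and truncation this holds for all bounded $\phi\in\cF$. Taking
$\phi=P_sg$, with $g\in C_c(E)$, and integrating in $s$, we obtain
$P_tf-f=\int_0^tP_sLf\,ds$ almost everywhere. Both sides are continuous, by
Lemma~\ref{logs} and the strong Feller property. Therefore
\[
 M^f_t=f(X_t)-f(X_0)-\int_0^tLf(X_s)\,ds
\]
is a martingale under every $\bP_x$. Since the admissible functions form an
algebra, $\langle M^f,M^g\rangle=\int\nabla f\cdot\nabla g\,ds$.

Partition $E^\circ$ into countably many Borel sets $A_j$ with compact closure in
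$E^\circ$. Choose $f_{ij}\in C_c^\infty(E^\circ)$ equal to the $i$th coordinate near
$\overline{A_j}$, and set
\begin{equation}\label{recover}
 W^i=\sum_j\int1_{A_j}(X_s)\,dM^{f_{ij}}_s .
\end{equation}
As no time is spent in $\Sigma$, L\'evy's theorem shows that $W$ is a Brownian
motion. The martingale $M^f-\int\nabla f\cdot dW$ has zero bracket, which proves
(b). If $\delta_0>1$, then $\int_0^t r_H^{-1}ds<\infty$ by Lemma~\ref{logs}, and (b)
holds for all $f\in C^2_c$. The solution is then classical.

In general $v=b-\frac12\nabla\log w$ satisfies $|v|\le C\Lambda$. By
Lemma~\ref{logs}(1), Novikov's condition holds for $\int v(X)\cdot dW$. Girsanov's
theorem turns the solution for $L$ into a solution for $\cL$.
\end{proof}

\subsection{Regularity along the Collision Set}

Fix $x_0\in E\cap\Sigma$, and use the coordinates $(z,y)$ of Section~2. Write
$\delta=\delta(x_0)$.

\begin{theorem}\label{regular}
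Let $u\in\cF$ be bounded and continuous, and suppose that $Lu=F$ weakly, with $F$
bounded. There are constants $C,\rho_1>0$ and an exponent $s$ with
\[
 \max\{0,2-\delta\}<s<2
\]
for which the following holds. If $x_1\in V$, $|x_1-x_0|\le\rho_1$ and
$\rho\le\rho_1$, then there is an affine function $\ell(y)$ such that
\begin{equation}\label{affine}
 |u-\ell|\le C\rho^s\text{ on }B(x_1,\rho),\qquad
 |\nabla\ell|\le C\rho^{\min\{s,1\}-1}.
\end{equation}
\end{theorem}

The proof compares $L$ with the model operator defined on $E_0=E_{x_0}$ by the
weight
\[
 w_0=\prod_{H\in\cH_{x_0}}\psi_H^{2k_H(x_0)} .
\]
By Proposition~\ref{frozen} and Remark~\ref{homog}, the results of
Section~\ref{secmm} hold for $w_0$ at all scales. Put
$B^0_\rho=E_0\cap\{|\xi|<\rho\}$. We need two lemmas, which are proved in
Appendix~\ref{app}.

\begin{lemma}\label{model}
There are constants $C_*$ and $s_0\in(\max\{0,2-\delta\},2]$ with the following
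property. If $v$ is $w_0$-harmonic in $B^0_{1/2}$ and $|v|\le1$, then there is an
affine function $\ell(y)$ with $|\nabla\ell|\le C_*$ and
$|v(\xi)-\ell(\xi)|\le C_*|\xi|^{s_0}$ on $B^0_{1/2}$.
\end{lemma}

\begin{lemma}\label{approx}
For every $\eps>0$ there is a $\rho_1>0$ with the following property. Let
$x_1\in V$, $|x_1-x_0|\le\rho_1$ and $\rho\le\rho_1$, and let $h$ be harmonic in
$B(x_1,\rho)$, with $|h|\le1$. Then there is a $w_0$-harmonic function $v$ on
$B^0_{1/2}$ such that $|v|\le1$ and $|h(x_1+\rho\xi)-v(\xi)|\le\eps$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{regular}]
Choose $s\ne1$ with $\max\{0,2-\delta\}<s<s_0$. Choose $\theta\le\frac14$ so that
$C_*\theta^{s_0}\le\theta^s/8$, and put $\eps=\theta^s/8$. Let $\rho_1\le1$ be
small enough for Lemma~\ref{approx}; it is decreased once more below. Set
\[
 R_j=\theta^j\rho_1,\qquad B_j=B(x_1,R_j),\qquad
 A=\rho_1^{-s}\|u\|_\infty+\|F\|_\infty .
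\]
Starting with $\ell_0=0$, we construct affine functions $\ell_j(y)$ such that
\begin{equation}\label{iterate}
 \sup_{B_j}|u-\ell_j|\le AR_j^s,\qquad
 |\nabla\ell_{j+1}-\nabla\ell_j|\le2C_*AR_j^{s-1}.
\end{equation}

Suppose that $\ell_0,\dots,\ell_j$ have been found. Summing a geometric series
gives $|\nabla\ell_j|\le CAR_j^{\min\{s,1\}-1}$, with $C$ independent of $\rho_1$.
By \eqref{local} and \eqref{parts}, $L\ell_j$ exists in the weak sense in $B_j$,
and $|L\ell_j|\le C|\nabla\ell_j|\Lambda$. Hence
\[
 h=u-\ell_j+G_{B_j}(F-L\ell_j)
\]
is harmonic in $B_j$. Fix $0<a<\min\{1,2-s\}$. By Lemma~\ref{logs}(2),
\[
 \|G_{B_j}(F-L\ell_j)\|_\infty\le CAR_j^{1-a+\min\{s,1\}}
 =CAR_j^{s}\,R_j^{\min\{1,2-s\}-a}\le\eps AR_j^s ,
\]
provided that $\rho_1$ is small, independently of $j$ and $x_1$. In particular
$|h|\le2AR_j^s$. Lemmas~\ref{approx} and~\ref{model} now give an affine function
$\ell(y)$ with $|\nabla\ell|\le2C_*AR_j^{s-1}$ and
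\[
 \sup_{B_{j+1}}|h-\ell|\le2AR_j^s\,(\eps+C_*\theta^{s_0})\le\tfrac12AR_{j+1}^s .
\]
Thus $\ell_{j+1}=\ell_j+\ell$ satisfies \eqref{iterate}. For
$R_{j+1}<\rho\le R_j$ the function $\ell_j$ satisfies \eqref{affine}.
\end{proof}

Let $\phi_\eps(y)$ be the convolution of $u|_V$ with an even mollifier at scale
$\eps$. If $V=\{0\}$, put $\phi_\eps=u(0)$. This convolution reproduces affine
functions. Using \eqref{affine} with $\rho=3\eps$ we see that, in a fixed
neighborhood of $x_0$ and for small $\eps$,
\begin{equation}\label{mollify}
\begin{gathered}
 |u-\phi_\eps|\le C\eps^s\quad\text{where }r\le2\eps,\\
 |\nabla\phi_\eps|\le C\eps^{\min\{s,1\}-1},\qquad
 |\nabla^2\phi_\eps|\le C\eps^{s-2}.
\end{gathered}
\end{equation}

\subsection{Uniqueness}

We can now prove Dynkin's formula for an arbitrary solution.

\begin{proposition}\label{dynkin}
Let $X$ be a solution for $L$ up to a stopping time $T$. Suppose that
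$\int_0^T\Lambda^2(X_t)\,dt$ and $\sup_{t\le T}|X_t|$ are bounded by a constant.
If $u$ and $F$ are as in Theorem~\ref{regular}, then
\[
 N_t=u(X_t)-\int_0^tF(X_{t'})\,dt',
\]
stopped at $T$, is a martingale.
\end{proposition}

\begin{proof}
Since $\Lambda\ge1$, both $T$ and $\sup_{t\le T}|N_t|$ are bounded. Call a
relatively open set $O\subset E$ \emph{good} if $\bE(N_\tau-N_\sigma)=0$ for all
stopping times $\sigma\le\tau\le T$ such that, on $\{\sigma<\tau\}$, the path
$X|_{[\sigma,\tau]}$ lies in a fixed compact subset of $O$. We must show that $E$
is good.

A union of good sets is good. To see this, cover the compact set by finitely many
balls whose closed doubles lie in good sets. Cut $[\sigma,\tau]$ at the successive
exit times from the double of a ball containing the current position. Each piece
contributes zero, by conditioning on the choice of ball. There are almost surely
finitely many pieces, and dominated convergence applies.

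The set $E^\circ$ is good. There the drift is locally bounded, so
$u\in W^{2,p}_{\rm loc}$ for all finite $p$, and the It\^o--Krylov
formula~\cite[\S2.10]{Kry} applies.

We show by induction on $\codim V_{x_0}$ that each $x_0\in E\cap\Sigma$ has a good
neighborhood. Let $O$ be a small ball about $x_0$. The points $x\in O\setminus V$
have $V_x\supsetneq V$, so $O\setminus V$ is good. Let $\sigma,\tau$ be stopping
times as above for $O$. Fix $s'$ with $\max\{0,2-\delta\}<s'<s$.

\smallskip\noindent\emph{Time spent near $V$.}
We use a regularized power of $r$, as is done for pair distances in~\cite{FJ}. If
$O$ is small enough, then \eqref{local} gives, for $0<\zeta\le1$,
\begin{align*}
 L(r^2+\zeta)^{s'/2}&=\frac{s'}2(r^2+\zeta)^{s'/2-1}
 \Big[Lr^2+(s'-2)\frac{r^2}{r^2+\zeta}\Big]\\
 &\ge\frac{s'}2(r^2+\zeta)^{s'/2-1}\,[2c-Cr\Lambda]
 \ \ge\ c'(r^2+\zeta)^{s'/2-1}-C\Lambda^2 .
\end{align*}
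Here $c,c'>0$ because $\delta+s'-2>0$. The last step uses
$Cr\Lambda\le c+C'r^2\Lambda^2$. Apply (b) and let $\zeta\to0$ to get
\begin{equation}\label{occupation}
 \bE\int_\sigma^\tau r(X_t)^{s'-2}\,dt\le C .
\end{equation}

\noindent\emph{The number of crossings.}
Put $\tau_0=\sigma$, and for $i\ge1$ let
\begin{align*}
 \sigma_i&=\tau\wedge\inf\{t\ge\tau_{i-1}:r(X_t)\le\eps\},\\
 \tau_i&=\tau\wedge\inf\{t\ge\sigma_i:r(X_t)\ge2\eps\}.
\end{align*}
Let $n_\eps=\#\{i:\sigma_i<\tau\}$ and $I=\bigcup_i[\sigma_i,\tau_i)$. On $I$ we have
$r\le2\eps$. From \eqref{occupation} and the Cauchy--Schwarz inequality,
\begin{equation}\label{time}
 \bE|I|\le C\eps^{2-s'},\qquad \bE\int_I\Lambda\,dt\le C\eps^{1-s'/2}.
\end{equation}
Over each completed interval $[\sigma_i,\tau_i]$ the function $r^2$ increases by at
least $3\eps^2$. At most one interval is incomplete, and over it $r^2$ decreases
by at most $\eps^2$. Apply (b) to $r^2$ on the first $j$ intervals and let
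$j\to\infty$. Since $|Lr^2|\le C(1+\eps\Lambda)$ on $I$, we obtain
\begin{equation}\label{count}
 3\eps^2\,\bE n_\eps\le4\eps^2+C\,\bE\int_I(1+\eps\Lambda)\,dt\le C\eps^{2-s'} .
\end{equation}

\noindent\emph{Conclusion.}
The intervals $[\tau_{i-1},\sigma_i]$ contribute nothing to $\bE(N_\tau-N_\sigma)$,
because $O\setminus V$ is good. On the intervals $[\sigma_i,\tau_i]$ we replace $u$
by $\phi_\eps$, to which (b) applies. Using \eqref{local}, \eqref{mollify},
\eqref{time} and \eqref{count}, we find
\begin{align*}
 |\bE(N_\tau-N_\sigma)|&\le C\eps^s\,\bE n_\eps+\bE\int_I\big(|L\phi_\eps|+|F|\big)\,dt\\
 &\le C\eps^{s-s'}+C\eps^{\min\{s,1\}-s'/2}.
\end{align*}
Both exponents are positive. Letting $\eps\to0$ shows that $O$ is good.
\end{proof}

\begin{theorem}\label{main}
If \eqref{S} holds, then from every $x\in E$ there is a solution for $\cL$, and
its law is unique. On each finite time interval this law is equivalent to
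$\bP_x$. If $\delta_0>1$ the solution is classical.
\end{theorem}

\begin{proof}
In view of Proposition~\ref{exist} and its proof, only uniqueness remains. Let
$(X,W)$ be a solution starting at $x$, under a measure $\bP$. Put
$v=b-\frac12\nabla\log w$ and
\[
 T_m=\inf\Big\{t:\int_0^t\Lambda^2(X_s)\,ds\ge m\ \text{ or }\ |X_t-x|\ge m\Big\}.
\]
Define $\mathbb Q$ by
\[
 \frac{d\mathbb Q}{d\bP}=\exp\Big(-\int_0^{T_m}v(X)\cdot dW-\frac12\int_0^{T_m}|v(X)|^2ds\Big).
\]
Under $\mathbb Q$, the process $X$ is a solution for $L$ up to $T_m$, with Brownian
motion $\widetilde W_t=W_t+\int_0^{t\wedge T_m}v(X)\,ds$.

For $g\in C_c(E)$ let $u=\int_0^\infty e^{-t}P_tg\,dt$. This function is bounded and
continuous, belongs to $\cF$, and satisfies $Lu=u-g$. Such functions form a core
for the generator of the Feller semigroup $P_t$. By Proposition~\ref{dynkin}, $X$
solves the martingale problem for that generator up to $T_m$. Continue the path
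after $T_m$ according to $\bP_{X_{T_m}}$, as in~\cite[\S6.1]{SV}. The result solves
the martingale problem for all time. The martingale problem for a Feller
generator has a unique solution~\cite[Theorem 4.4.1]{EK}. Hence the
$\mathbb Q$-law of $X$ stopped at $T_m$ is the same as under $\bP_x$.

By (a) and (b), formula \eqref{recover} expresses $\widetilde W$, up to $T_m$, as a
functional of $X$. So
\[
 \frac{d\bP}{d\mathbb Q}=\exp\Big(\int_0^{T_m}v(X)\cdot d\widetilde W-\frac12\int_0^{T_m}|v(X)|^2ds\Big)
\]
is a functional of the stopped path, determined by $\bP_x$ and $v$. The $\bP$-law of
the stopped path is therefore determined as well. Finally $T_m\to\infty$, by (a).
\end{proof}

Allowing variable couplings makes it easy to localize the theorem.

\begin{corollary}\label{localize}
Do not assume \eqref{S}. Let $E_{\rm st}$ be the set of points of $E$ near which
$\delta$ has a positive lower bound on $E\cap\Sigma$, and let $K\subset E_{\rm st}$
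be compact. From every point of $K$ there is a solution up to the first exit from
$K$, and the law of the stopped solution is unique.
\end{corollary}

\begin{proof}
Choose $\chi\in C_c^\infty(\R^n)$ with $0\le\chi\le1$, equal to $1$ near $K$, whose
support meets $E$ only in $E_{\rm st}$. Replace $k_H$ by $\chi k_H$ and $b_0$ by
$1_Kb_0$. On $K$ this changes neither $\cL$ nor $\Lambda$. The new dimension is
$\chi\delta+(1-\chi)\codim V_x$, so \eqref{S} holds. Now apply
Proposition~\ref{exist}, and repeat the preceding proof with $T_m$ replaced by its
minimum with the exit time.
\end{proof}

\section{Applications to Particle Systems}

\subsection{The Two-component Coulomb Gas}

The system \eqref{coulomb} corresponds to $E=\R^{2N}$, with the subspaces
$H=\{x_i=x_j\}$, the functions $\psi_H=|x_i-x_j|$ and the couplings
$k_H=\gamma q_iq_j$. Its Gibbs density is
\[
 w=\prod_{i<j}|x_i-x_j|^{2\gamma q_iq_j}.
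\]
If $m\ge2$ of the charges have the same sign and $\gamma m\ge2$, then $1/w$ is not
locally integrable.

\begin{theorem}\label{plasma}
Let $N\ge2$ and $q_i=\pm1$.
\begin{enumerate}
\item If $0<\gamma<1$, then \eqref{coulomb} has a solution from every
$x\in\R^{2N}$, unique in law. These laws form a strong Feller diffusion that is
reversible for $w\,dx$.
\item For such $\gamma$ there is a constant $C$ such that, for all $t>0$, the
density of $X_t$ with respect to Lebesgue measure lies between
$C^{-1}\Pi_t(y)e^{-C|x-y|^2/t}$ and $C\,\Pi_t(y)e^{-|x-y|^2/Ct}$, where
\[
 \Pi_t(y)=t^{-N}\prod_{i<j}\Big(\frac{|y_i-y_j|}{\sqrt t+|y_i-y_j|}\Big)^{2\gamma q_iq_j}.
\]
\item If $\gamma<\frac12$, the solution is classical.
\item Suppose that in the configuration $x$ two opposite charges coincide, and
there is no other coincidence. Then no solution starts from $x$ if $\gamma\ge1$,
and no classical solution starts from $x$ if $\gamma\ge\frac12$.
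\end{enumerate}
\end{theorem}

\begin{proof}
The dimension $\delta(x)$ is a sum over the clusters of coinciding particles. For
$\gamma<1$, a cluster of $m\ge2$ particles with total charge $Q$ contributes
\[
 2(m-1)+\gamma(Q^2-m)\ge(2-\gamma)m-2\ge2-2\gamma .
\]
Thus \eqref{S} holds with $\delta_0=2-2\gamma$, and $\cL=L$. Theorem~\ref{main}
gives (1) and (3). The density is $p_t(y,x)w(y)$, so (2) follows from
\eqref{gauss} and Remark~\ref{homog}.

In (4) we have $\delta(x)=2-2\gamma$. For $\gamma\ge1$ we apply
Remark~\ref{sharp}. For $\frac12\le\gamma<1$, remove $e$ from \eqref{local} by an
equivalent change of measure. Up to a positive stopping time, $r(X)$ is then a
Bessel process of dimension at most $1$ starting at $0$. For such a process
$\int_0^tr^{-1}ds=\infty$ for all $t>0$; see~\cite[Exercise XI.1.26]{RY}.
\end{proof}

The dimension $\delta$ does not depend on the functions $\psi_H$. The same
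conclusions therefore hold if $|\xi|$ is replaced in the interaction by
$|\xi|\exp(-\xi_1^2/|\xi|^2)$. This gives the anisotropic potential
$-\log|\xi|+\xi_1^2/|\xi|^2$ of edge dislocations.

\subsection{Inhomogeneous Media}

Consider $N$ particles in $\R^d$ that obey
\begin{equation}\label{inhom}
 dX^i_t=dW^i_t+\sum_{j\ne i}\lambda_{ij}(X_t)\frac{X^i_t-X^j_t}{|X^i_t-X^j_t|^2}\,dt .
\end{equation}
When $d=1$ we keep the particles in increasing order. We assume that the
functions $\lambda_{ij}$ are $C^1$, bounded together with their gradients, and
that $\lambda_{ij}=\lambda_{ji}$ where $x_i=x_j$. The drift need not be a
gradient.

\begin{corollary}\label{media}
Suppose that for every configuration $x$, and every maximal set $J$ of two or more
particles that coincide in $x$,
\[
 d\,(\#J-1)+\sum_{i,j\in J,\ i\ne j}\lambda_{ij}(x)\ge\delta_0>0 .
\]
Then \eqref{inhom} has a solution from every initial configuration, unique in law.
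It is classical if $\delta_0>1$.
\end{corollary}

\begin{proof}
Take $k_H=\frac12(\lambda_{ij}+\lambda_{ji})$ for $H=\{x_i=x_j\}$. The rest of the
drift is bounded, since $|\lambda_{ij}-\lambda_{ji}|\le C|x_i-x_j|$. The hypothesis
is \eqref{S}.
\end{proof}

For example, let $\lambda_{ij}=-\vartheta(x_i)/N$ and $d=2$. This is the
Keller--Segel system with a sensitivity $\vartheta$ that depends on position. A
cluster of $m$ particles at the point $p$ contributes $(m-1)(2-m\vartheta(p)/N)$.
The system is thus globally well posed in law if $\sup\vartheta<2$. In general,
Corollary~\ref{localize} gives uniqueness until some $m\ge2$ particles meet at a
point where $m\vartheta\ge2N$.

For $d=1$ and $\lambda_{ij}=\lambda(x_i)$ we obtain Dyson's model with a variable
parameter. It is well posed in law if $\inf\lambda>-1/N$, so $\lambda$ may change
sign.

We end with three questions that the method leaves open.
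\begin{enumerate}
\item Is \eqref{inhom} well posed when $\lambda_{ij}\ne\lambda_{ji}$ on
$\{x_i=x_j\}$? The part of the drift that is not a gradient is then of critical
size.
\item How do the constants in Theorem~\ref{plasma} depend on $N$?
\item What is the best exponent in Lemma~\ref{model} for a given cluster of
charges?
\end{enumerate}

\appendix
\section{Lemmas for the Proof of Theorem~\ref{regular}}\label{app}

We write $\mu_0$ and $\cE_0$ for the measure and the form defined by $w_0$.

\begin{proof}[Proof of Lemma~\ref{model}]
If $\delta\ge2$, take $\ell=v(0)$ and $s_0=\min\{\alpha,1\}$, using
Theorem~\ref{harnack}(2). Assume from now on that $\delta<2$. It suffices to prove
the estimate in a ball of fixed radius about $0$.

\smallskip\noindent\emph{Spherical means.}
Let $S$ be the unit sphere of $V^\perp$, intersected with $E_0$. It is connected.
Indeed $E_0\cap V^\perp$ is a convex cone, and it is a half-line if
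$\dim V^\perp=1$. By homogeneity,
\[
 d\mu_0=r^{\delta-1}\,dr\,d\nu(\theta)\,dy,\qquad z=r\theta,
\]
where $\nu$ is a finite measure on $S$. Let $\bar f(r,y)$ be the $\nu$-mean of
$f(r\theta,y)$. If $f$ is smooth then $\bar f$ is Lipschitz, and averaging commutes
with $\pa_r$ and $\nabla_y$. Hence
\[
 \cE_0(\bar f,g)=\cE_0(\bar f,\bar g)=\cE_0(f,\bar g),\qquad
 \cE_0(\bar f,\bar f)\le\cE_0(f,f).
\]
By density these relations extend to the form domain. It follows that $\bar v$ is
harmonic in $B^0_{1/2}$, and so is $v^\perp=v-\bar v$. It also follows that, off
$V$, a function of $(r,y)$ is harmonic exactly when it is annihilated by
\begin{equation}\label{bessel}
 \pa_r^2+\frac{\delta-1}r\,\pa_r+\Delta_y .
\end{equation}

\noindent\emph{The radial part.}
The form $\cE_0$ is invariant under translations along $V$, so the difference
quotients of $\bar v$ in $y$ are harmonic. They are locally bounded in $L^2(\mu_0)$,
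by Caccioppoli's inequality. By Theorem~\ref{harnack}(2) they are locally bounded
and equicontinuous. Their limits, the components of $\nabla_y\bar v$, are thus
bounded harmonic functions on a smaller ball. Repeating the argument bounds
$\nabla_y^2\bar v$.

Test the equation for $\bar v$ with functions $\phi(r)\varphi(y)$, where $\phi$
approximates the indicator of an interval $[0,r]$. This gives
\[
 r^{\delta-1}\pa_r\bar v(r,y)=-\int_0^rt^{\delta-1}\Delta_y\bar v(t,y)\,dt .
\]
Hence $|\pa_r\bar v|\le Cr$. If $\ell$ is the first order Taylor polynomial of
$\bar v(0,\cdot)$ at $0$, then $|\nabla\ell|\le C$ and
\begin{equation}\label{radial}
 |\bar v(\xi)-\ell(\xi)|\le C|\xi|^2 .
\end{equation}

\noindent\emph{A first bound for $v^\perp$.}
The function $v^\perp$ is continuous, is bounded by $2$, and vanishes on $V$. For
$y_1\in V$ with $|y_1|\le\frac14$, put
\[
 \Psi=r^{2-\delta}-\frac{\dim V}{\delta}\,r^2+|y-y_1|^2 .
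\]
By \eqref{bessel}, $\Psi$ is harmonic off $V$. Fix $r_1\le\frac18$ so small that
$\Psi\ge\frac12r^{2-\delta}+|y-y_1|^2$ for $r\le r_1$. Consider the cylinder
$E_0\cap\{r<r_1,\ |y-y_1|<r_1\}$. For a fixed large $C$ we have
$\pm v^\perp\le C\Psi$ on its relative boundary, and also on $V$. The Harnack
inequality implies the strong maximum principle off $V$, so these inequalities
hold throughout the cylinder. Setting $y=y_1$, we conclude that
\[
 K(\rho)=\sup_{B^0_\rho\setminus V}\frac{|v^\perp|}{r^{2-\delta}}
\]
is bounded by a constant for $\rho\le r_1$.

\smallskip\noindent\emph{Improving the exponent.}
Let $\rho\le r_1$. The two functions
\[
 h_\pm=K(\rho)\,r^{2-\delta}\pm v^\perp
\]
are non-negative and harmonic in $B^0_\rho\setminus V$. Their spherical means both
equal $K(\rho)r^{2-\delta}$. Let $(z,y)\in B^0_{\rho/4}\setminus V$ and $r=|z|$. The
connected set $rS\times\{y\}$ is covered by a chain of balls of radius $r/4$,
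centered on it, whose doubles lie in $B^0_\rho\setminus V$. The number of these
balls does not depend on $r$ or $y$. By the Harnack inequality, the minimum of
$h_\pm$ on this set is at least a fixed fraction $c\in(0,1)$ of its mean. In other
words,
\[
 K(\rho)r^{2-\delta}\pm v^\perp(z,y)\ge c\,K(\rho)r^{2-\delta}.
\]
Thus $K(\rho/4)\le(1-c)K(\rho)$. Iterating, we get
$|v^\perp(\xi)|\le C|\xi|^{2-\delta+\alpha'}$, where $4^{-\alpha'}=1-c$. Together with
\eqref{radial} this proves the lemma, with $s_0=\min\{2,2-\delta+\alpha'\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{approx}]
Suppose that the claim fails for some $\eps$. Then there are points $x_j\to x_0$ in
$V$, radii $R_j\to0$, and harmonic functions $h_j$ on $B(x_j,R_j)$, bounded by $1$,
that admit no such approximation. Put $v_j(\xi)=h_j(x_j+R_j\xi)$. For large $j$
this function is defined on $B^0_1$, and is harmonic for the weight
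$w_j(\xi)=c_jw(x_j+R_j\xi)$, where $c_j$ is any positive constant.

For $H\in\cH_{x_0}$ we have $\psi_H(x_j+R_j\xi)=R_j\psi_H(\xi)$. Since
$R_j\log R_j\to0$, we can choose $c_j$ so that
\[
 w_j(\xi)=(1+o(1))\prod_{H\in\cH_{x_0}}\psi_H(\xi)^{2k_H(x_j+R_j\xi)},
\]
uniformly on $B^0_1$. Let $\Sigma_0$ be the union of the subspaces in $\cH_{x_0}$.
Then $w_j\to w_0$ locally uniformly off $\Sigma_0$. Moreover
$w_j\le C\prod_{H\in\cH_{x_0}}r_H^{2k_H(x_0)-2\eta}$, which is integrable by
Proposition~\ref{frozen}.

By Theorem~\ref{harnack}(2), a subsequence of $v_j$ converges uniformly on
$B^0_{3/4}$ to a function $v$ with $|v|\le1$. Caccioppoli's inequality gives
\[
 \int_{B^0_{3/4}}|\nabla v_j|^2w_j\,d\xi\le C .
\]
Hence $\nabla v_j\to\nabla v$ weakly in $L^2$ on compact subsets of
$B^0_{3/4}\setminus\Sigma_0$, and $\int_{B^0_{3/4}}|\nabla v|^2d\mu_0\le C$. By
Corollary~\ref{HW}, $v$ is locally in the domain of $\cE_0$.

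Let $\phi$ be smooth and supported in $\{|\xi|<\frac12\}$, so that
$\int\nabla v_j\cdot\nabla\phi\,w_j\,d\xi=0$. We can pass to the limit in the part of
this integral that lies outside a neighborhood $O$ of $\Sigma_0$. The remaining
part is at most $C\big(\int_{O\cap B^0_1}w_j\big)^{1/2}$, which tends to zero
uniformly in $j$ as $O$ shrinks. Therefore $\cE_0(v,\phi)=0$, and $v$ is
$w_0$-harmonic in $B^0_{1/2}$. As $v_j\to v$ uniformly, this contradicts the choice
of $h_j$.
\end{proof}

\begin{small}
\begin{thebibliography}{99}

\bibitem{BK} S.~E. Boutiah and D.~Kinzebulatov, \emph{Upper bound on heat kernels
of finite particle systems of Keller--Segel type}, arXiv:2508.10892.

\bibitem{BKM} S.~E. Boutiah, D.~Kinzebulatov and K.~R. Madou, \emph{Uniform
many-particle spectral gap inequality and heat kernel bounds for strong attractive
interactions}, arXiv:2609.17333.

\bibitem{Caf} L.~Caffarelli, \emph{Interior a priori estimates for solutions of
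fully non-linear equations}, Ann. of Math. 130 (1989).

\bibitem{CP} P.~Cattiaux and L.~P\'ed\`eches, \emph{The 2-D stochastic
Keller--Segel particle model: existence and uniqueness}, ALEA 13 (2016).

\bibitem{EM} C.~L. Epstein and R.~Mazzeo, \emph{Harnack inequalities and heat
kernel estimates for degenerate diffusion operators arising in population
biology}, Appl. Math. Res. Express (2016).

\bibitem{EK} S.~Ethier and T.~Kurtz, \emph{Markov Processes: Characterization and
Convergence}, Wiley, 1986.

\bibitem{FKS} E.~Fabes, C.~Kenig and R.~Serapioni, \emph{The local regularity of
solutions of degenerate elliptic equations}, Comm. Partial Differential Equations
7 (1982).

\bibitem{FJ} N.~Fournier and B.~Jourdain, \emph{Stochastic particle approximation
of the Keller--Segel equation and two-dimensional generalization of Bessel
processes}, Ann. Appl. Probab. 27 (2017).

\bibitem{FT} N.~Fournier and Y.~Tardy, \emph{Collisions of the supercritical
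Keller--Segel particle system}, J. Eur. Math. Soc.; arXiv:2110.08490.

\bibitem{HK} P.~Haj{\l}asz and P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem.
Amer. Math. Soc. 145 (2000).

\bibitem{HS} W.~Hebisch and L.~Saloff-Coste, \emph{On the relation between
elliptic and parabolic Harnack inequalities}, Ann. Inst. Fourier 51 (2001).

\bibitem{Hof} A.~J. Hoffman, \emph{On approximate solutions of systems of linear
inequalities}, J. Research Nat. Bur. Standards 49 (1952).

\bibitem{Jer} D.~Jerison, \emph{The Poincar\'e inequality for vector fields
satisfying H\"ormander's condition}, Duke Math. J. 53 (1986).

\bibitem{Kry} N.~V. Krylov, \emph{Controlled Diffusion Processes}, Springer, 1980.

\bibitem{KW} Y.~Kwon and R.~J. Williams, \emph{Reflected Brownian motion in a cone
with radially homogeneous reflection field}, Trans. Amer. Math. Soc. 327 (1991).

\bibitem{Mal} J.~Ma{\l}ecki, \emph{Generalized Bessel--Dunkl diffusions},
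arXiv:2605.23529.

\bibitem{MPS} P.~van Meurs, M.~A. Peletier and T.~Slangen, \emph{Global existence
and mean-field limit for a stochastic interacting particle system of signed
Coulomb charges}, arXiv:2410.15855.

\bibitem{MT} P.~van Meurs and Y.~Tardy, \emph{Strong well-posedness of a singular
SDE for signed Coulomb particles}, arXiv:2605.16788.

\bibitem{Pop} C.~A. Pop, \emph{Existence, uniqueness and the strong Markov
property of solutions to Kimura diffusions with singular drift}, arXiv:1406.0745.

\bibitem{RY} D.~Revuz and M.~Yor, \emph{Continuous Martingales and Brownian
Motion}, 3rd ed., Springer, 1999.

\bibitem{STV} Y.~Sire, S.~Terracini and S.~Vita, \emph{Liouville type theorems and
regularity of solutions to degenerate or singular problems, part I: even
solutions}, Comm. Partial Differential Equations 46 (2021).

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan, \emph{Multidimensional Diffusion
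Processes}, Springer, 1979.

\bibitem{St1} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces I}, J. Reine
Angew. Math. 456 (1994).

\bibitem{St3} K.-T. Sturm, \emph{Analysis on local Dirichlet spaces III. The
parabolic Harnack inequality}, J. Math. Pures Appl. 75 (1996).

\bibitem{Tardy} Y.~Tardy, \emph{Existence, uniqueness, Feller property and
Dirichlet form of the Keller--Segel particle system up to blow up},
arXiv:2611.08207.

\bibitem{TW} L.~M. Taylor and R.~J. Williams, \emph{Existence and uniqueness of
semimartingale reflecting Brownian motions in an orthant}, Probab. Theory Related
Fields 96 (1993).

\end{thebibliography}
\end{small}
\end{document}
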